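\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Extensions of groups of Lie type and the inverse Galois problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse Galois problem for every finite group whose non-abelian composition factors are among the groups $G_2(\FF_p)$, $F_4(\FF_p)$ and $E_8(\FF_p)$, with $p$ larger than the Coxeter number, and whose abelian composition factors have odd orders dividing none of the corresponding integers $p-1$. We also realize over $\QQ$ every extension of $\PSL_2(\FF_p)$, $p\geq 5$, by a group of order prime to $p^2-1$. In particular, all finite $p$-Frattini covers of these simple groups are Galois groups over $\QQ$.
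\end{abstract}

\maketitle

\section{Introduction}

Realizing the composition factors of a finite group as Galois groups over $\QQ$ is not known to be enough to realize the group. Two classical theorems do allow one to pass from the factors to the group. Shafarevich's theorem applies when all the factors are abelian \cite[\S9.6]{NSW}. Matzat's theorem applies when all the factors are non-abelian and have so-called GAR-realizations \cite[Ch.~IV, \S3]{MM}. Much less is known when both kinds of factor occur, the basic difficulty being a non-split extension of a simple group by a solvable one.

For example, $\PSL_2(\FF_p)$, $G_2(\FF_p)$, $F_4(\FF_p)$ and $E_8(\FF_p)$ are Galois groups over $\QQ$ for all primes $p\geq 7$, cf.~\cite{Zyw1}, \cite{FF}, \cite{GLY}, \cite{Yun}, \cite{GM}. Their split extensions by nilpotent groups are then Galois groups as well \cite[\S9.6]{NSW}. Some non-split extensions, with kernel built from the adjoint module, come from $p$-adic representations; see \cite{Yun} and \cite{KLR}. To our knowledge, it has remained open whether \emph{every} extension of one of these groups by a $p$-group is a Galois group over $\QQ$. These extensions include the finite $p$-Frattini covers, on which Fried's modular towers are based \cite{Fried}.

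We will answer this question for all $p$ larger than the Coxeter number. For the three exceptional types, we will in fact allow any number of abelian and non-abelian composition factors, stacked in any order. The general theorem is stated in \S\ref{SS:general}, and its two applications are given in \S\ref{SS:exceptional} and \S\ref{SS:PSL2}.

We write $\Gamma=\Gal(\Qbar/\QQ)$. For each prime $v$, we fix a decomposition group $\Gamma_v=\Gal(\Qbar_v/\QQ_v)\subseteq\Gamma$ with inertia subgroup $I_v$. Homomorphisms and cocycles are continuous. An extension of $T$ \emph{by} $N$ has kernel $N$ and quotient $T$. When a prime $p$ has been fixed, $\omega\colon\Gamma\to\FF_p^\times$ is the mod $p$ cyclotomic character, and $\FF_p(m)$ is the group $\FF_p$ on which $\delta\in\FF_p^\times$ acts by $\delta^m$ and $\Gamma$ acts by $\omega^m$.

\subsection{General results}\label{SS:general}

For solvable kernels, Neukirch reduced embedding problems to local questions.

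\begin{theorem}[Neukirch]\label{T:Neukirch}
Let $\varphi\colon\Gamma\to Q$ be a surjection onto a finite group, and let $H\to Q$ be a surjection of finite groups. Assume that the kernel of $H\to Q$ is solvable and that its order is prime to the number of roots of unity in the fixed field of $\ker\varphi$. Assume also that $\varphi|_{\Gamma_v}$ lifts to a homomorphism $\psi_v\colon\Gamma_v\to H$ for every prime $v$. Then, for any finite set of primes $S$, there is a surjective lift $\psi\colon\Gamma\to H$ of $\varphi$ such that $\psi|_{\Gamma_v}$ is conjugate to $\psi_v$ for all $v\in S$.
\end{theorem}
\begin{proof}
This is the main theorem of \cite{Neu}; see also \cite[\S9.5]{NSW}. No hypothesis is needed at the real place, since the kernel has odd order.
\end{proof}

Our task is to find Galois extensions for which the local lifts exist whatever the extension of groups may be, and to preserve this property when non-abelian factors are added.

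We call a finite simple group \emph{admissible} if it is one of
\[
G_2(\FF_p)\ \ (p\geq 7),\qquad F_4(\FF_p)\ \ (p\geq 13),\qquad E_8(\FF_p)\ \ (p\geq 31),
\]
and we call the prime $p$ its characteristic. In each case, the bound says that $p$ exceeds the Coxeter number.

Fix a finite Galois extension $K/\QQ$, a finite group $E$, and a surjection $E\to\Gal(K/\QQ)$ with kernel $N$. Assume that every non-abelian composition factor of $N$ is admissible. Let $\Sigma$ be the set of characteristics of these factors, and let $\Pi$ be the set of orders of the abelian composition factors of $N$. The sets of primes $\Sigma$ and $\Pi$ may overlap. Denote by $e_v$ and $f_v$ the ramification index and residue degree of a prime $v$ in $K$.

\begin{theorem}\label{T:main}
Assume the following:
\begin{enumerate}[\rm(a)]
\item\label{a} If $\ell\in\Pi$ and $p\in\Sigma$, then $\ell\nmid p-1$.
\item\label{b} If $\ell\in\Pi$, then $[K(\mu_\ell):K]$ is even. In particular, $2\notin\Pi$.
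\item\label{c} If $\ell\in\Pi$ divides $e_v$ for a prime $v$, then $v=\ell$ and $\ell-1\nmid e_v$.
\item\label{d} If $p\in\Sigma$, then $e_p=1$ and $p\nmid f_p$.
\end{enumerate}
Then the quotient map $\Gamma\to\Gal(K/\QQ)$ lifts to a surjective homomorphism $\Gamma\to E$.
\end{theorem}

The delicate primes are those in $\Sigma\cap\Pi$. At such a prime $p$, the local fields that we construct contain $\mu_p$ and may be wildly ramified, so local embedding problems with a $p$-group as kernel could be obstructed. We will specialize a rigid cover close to a branch point with regular unipotent monodromy. The wild ramification is then described by classes in $H^1(\Gamma_p,\FF_p(m))$, where $m$ runs over the exponents of the Weyl group. We can remove the class with $m=1$. The remaining exponents are all \emph{odd}, and this will place the wild ramification inside a free pro-$p$ extension of $\QQ_p(\mu_p)$.

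\begin{remark}
\begin{enumerate}[\rm(i)]
\item We prove nothing about abelian factors whose order $\ell$ divides $p-1$. Our local fields contain $\QQ_p(\mu_p)$, and for such $\ell$ this field lies in no cyclic extension of $\QQ_p$ of degree $\ell(p-1)$.
\item The proof produces extensions of $\QQ$. It does not produce regular extensions of $\QQ(t)$, which are the subject of \cite{Fried}.
\end{enumerate}
\end{remark}

\subsection{Groups with exceptional composition factors}\label{SS:exceptional}

The case $K=\QQ$ gives a criterion that involves only the composition factors of a group. The short deduction is in \S\ref{SS:ex1}.

\begin{theorem}\label{T:exceptional}
Let $E$ be a finite group whose non-abelian composition factors are admissible, of characteristics $p_1,\ldots,p_n$. Suppose that every abelian composition factor of $E$ has order prime to $2\prod_i(p_i-1)$. Then $E$ is a Galois group over every number field.
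\end{theorem}

In particular, every extension of an admissible group of characteristic $p$ by a finite $p$-group is a Galois group over $\QQ$. This includes its finite $p$-Frattini covers. It also includes $G_2(R)$, $F_4(R)$ and $E_8(R)$ for all finite commutative local rings $R$ with residue field $\FF_p$, with $p$ in the ranges above.

When the $p_i$ are Fermat primes, all odd orders are allowed. For instance, a finite group is a Galois group over $\QQ$ as soon as each of its composition factors has odd order or is one of $G_2(\FF_{17})$, $F_4(\FF_{17})$ and $E_8(\FF_{257})$.

\subsection{Extensions of $\PSL_2$}\label{SS:PSL2}

We can also take for $K$ one of the fields that Zywina \cite{Zyw2} obtained from newforms of weight $3$. In \S\ref{SS:ex2}, we check the hypotheses of Theorem~\ref{T:main} for these fields and obtain the following.

\begin{theorem}\label{T:PSL2}
Let $p\geq 5$ be a prime. Let $q=p$, or let $q=p^3$ with $p\equiv\pm2,\pm3,\pm4,\pm6\pmod{13}$. Then every extension of $\PSL_2(\FF_q)$ by a finite group of order prime to $p^2-1$ is a Galois group over $\QQ$.
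\end{theorem}

Thus, for every $p\geq5$, all finite $p$-Frattini covers of $\PSL_2(\FF_p)$ occur over $\QQ$. So does $\SL_2(R)/\{\pm1\}$ for every finite commutative local ring $R$ with residue field $\FF_p$.

\section{Quotients of local Galois groups}\label{S:local}

Let $\Pi$ be a set of odd primes. A \emph{$\Pi$-group} is a finite group whose order is divisible only by primes in $\Pi$. We call a profinite group \emph{$\Pi$-projective} if its Sylow $\ell$-subgroups are free pro-$\ell$ groups (possibly trivial) for all $\ell\in\Pi$. This property passes to closed subgroups.

\subsection{Lifting homomorphisms}

\begin{lemma}\label{L:lift}
Let $P$ be $\Pi$-projective, and let $H\to Q$ be a surjection of finite groups whose kernel is a solvable $\Pi$-group. Then every homomorphism $P\to Q$ lifts to $H$.
\end{lemma}
\begin{proof}
By induction, we may assume that the kernel $A$ is an elementary abelian $\ell$-group with $\ell\in\Pi$. The obstruction lies in $H^2(P,A)$. This group vanishes because restriction to a Sylow $\ell$-subgroup is injective and a free pro-$\ell$ group has cohomological dimension at most $1$.
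\end{proof}

\begin{lemma}\label{L:easy}
Let $k/\QQ_v$ be a finite Galois extension with ramification index $e$. Assume that if $\ell\in\Pi$ divides $e$, then $\ell=v$ and $v-1\nmid e$. Then the maximal unramified extension $k^\ur$ of $k$ lies in a Galois extension of $\QQ_v$ with $\Pi$-projective Galois group.
\end{lemma}
\begin{proof}
The group $\Gal(k^\ur/\QQ_v)$ is an extension of $\widehat\ZZ$ by a group of order $e$. If no prime of $\Pi$ divides $e$, then its Sylow $\ell$-subgroups are isomorphic to $\ZZ_\ell$ for $\ell\in\Pi$, and we are done.

Otherwise, $v\in\Pi$ and $v-1\nmid e$, so $k^\ur$ does not contain $\mu_v$. Let $L$ be the maximal pro-$v$ extension of $k^\ur$; it is Galois over $\QQ_v$. For $\ell\in\Pi-\{v\}$, the Sylow $\ell$-subgroups of $\Gal(L/\QQ_v)$ are still isomorphic to $\ZZ_\ell$. Let $k_0\subseteq k^\ur$ be the fixed field of a Sylow $v$-subgroup of $\Gal(k^\ur/\QQ_v)$. Then $L$ is the maximal pro-$v$ extension of $k_0$, and $\Gal(L/k_0)$ is a Sylow $v$-subgroup of $\Gal(L/\QQ_v)$. Inflation gives an injection
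\[
H^2(\Gal(L/k_0),\FF_v)\hookrightarrow H^2(k_0,\FF_v)=\varinjlim H^2(k',\FF_v),
\]
where $k'$ runs over the finite extensions of $\QQ_v$ in $k_0$. By local duality, $H^2(k',\FF_v)$ is dual to $\mu_v(k')=1$. Therefore $\Gal(L/k_0)$ is free.
\end{proof}

\subsection{A free quotient at $p$}

Lemma~\ref{L:easy} says nothing about wildly ramified extensions of $\QQ_p(\mu_p)$ when $p\in\Pi$. The next proposition handles the ones that we need. It is an instance of the existence of equivariant free quotients of Demu\v skin groups, a question studied by Wingberg \cite{Win}. We give a direct proof.

\begin{proposition}\label{P:free}
Let $p\geq5$ be a prime and set $J=\{3,5,\ldots,p-2\}$. There is a Galois extension $\mathcal L_p/\QQ_p$ containing $\mu_p$ such that:
\begin{enumerate}[\rm(i)]
\item $\Gal(\mathcal L_p/\QQ_p(\mu_p))$ is a free pro-$p$ group;
\item for each $m\in J$, every cocycle $\Gamma_p\to\FF_p(m)$ vanishes on $\Gal(\Qbar_p/\mathcal L_p)$.
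\end{enumerate}
\end{proposition}
\begin{proof}
By local duality, $H^2(\Gamma_p,\FF_p(m))=0$ unless $m\equiv1\pmod{p-1}$. The Euler characteristic formula then shows that $H^1(\Gamma_p,\FF_p(m))$ has dimension $1$ for $m\in J$. Choose a cocycle $b_m$ representing a generator.

Let $F$ be the free pro-$p$ group on generators $x_m$ with $m\in J$. Let $\Delta=\FF_p^\times$ act on $F$ by $\delta\cdot x_m=x_m^{[\delta]^m}$, where $[\delta]\in\ZZ_p^\times$ is the Teichm\"uller lift. Define $F_1=F$ and $F_{n+1}=F_n^p[F_n,F]$; we have $[F_i,F_j]\subseteq F_{i+j}$. Since $F/F_2=\bigoplus_{m\in J}\FF_p(m)$, we have a homomorphism
\[
\psi_2=\big((b_m)_{m\in J},\,\omega\big)\colon\Gamma_p\to(F/F_2)\rtimes\Delta.
\]
Each $b_m$ is non-zero on $\ker\omega$, because $\Delta$ has order prime to $p$. The $\Delta$-modules $\FF_p(m)$ with $m\in J$ are pairwise non-isomorphic, so $\psi_2(\ker\omega)=F/F_2$ and $\psi_2$ is surjective. None of these modules is trivial, so the abelianization of $\psi_2(\Gamma_p)$ is $\Delta$.

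We now construct homomorphisms $\psi_n\colon\Gamma_p\to(F/F_n)\rtimes\Delta$ that lift $\psi_2$. The module $F_2/F_3$ is spanned by the elements $x_m^p$ and $[x_m,x_{m'}]$, on which $\delta$ acts by $\delta^m$ and $\delta^{m+m'}$. We have $m\not\equiv1\pmod{p-1}$. We also have $m+m'\not\equiv1\pmod{p-1}$, since $m+m'$ is even. So $H^2(\Gamma_p,F_2/F_3)=0$ and a lift $\psi_3$ exists.

Suppose that $\psi_n$ has been constructed for some $n\geq3$. Set
\[
W=F_{n-1}/F_{n+1}\quad\text{and}\quad W_0=F_n/F_{n+1}.
\]
The group $W$ is abelian since $2(n-1)\geq n+1$, and $F_2$ acts trivially on it. So $W$ is a $\Gamma_p$-module via $\psi_2$. We claim that the map
\begin{equation}\label{E:zero}
H^2(\Gamma_p,W_0)\to H^2(\Gamma_p,W)
\end{equation}
is zero. By local duality, it suffices to show that every $\Gamma_p$-equivariant homomorphism $f\colon W\to\mu_{p^\infty}$ is trivial on $W_0$. If the image of $f$ contained $\mu_{p^2}$, then $\Gal(\QQ_p(\mu_{p^2})/\QQ_p)$ would be a quotient of $\psi_2(\Gamma_p)$, whose abelianization has order $p-1$. So $f(W)\subseteq\mu_p$, and $f$ is trivial on $p$-th powers. The group $\ker\omega$ acts trivially on $\mu_p$ and maps onto $F/F_2$, so $f$ is also trivial on the image of $[F_{n-1},F]$. These elements generate $W_0$, which proves the claim.

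The obstruction to lifting $\psi_n$ to $(F/F_{n+1})\rtimes\Delta$ lies in $H^2(\Gamma_p,W_0)$. Its image under (\ref{E:zero}) is the obstruction to lifting $\psi_n\bmod F_{n-1}$ to the same group. By the claim, there is a homomorphism $\psi_{n+1}$ with $\psi_{n+1}\equiv\psi_n\pmod{F_{n-1}}$. It lifts $\psi_2$ because $n-1\geq2$.

The $\psi_n$ converge to a homomorphism $\psi\colon\Gamma_p\to F\rtimes\Delta$ that lifts $\psi_2$. Let $\mathcal L_p$ be the fixed field of its kernel. The group $\Gal(\mathcal L_p/\QQ_p(\mu_p))$ is a closed subgroup of $F$ and hence is free. Finally, a cocycle with values in $\FF_p(m)$, $m\in J$, is the sum of a multiple of $b_m$ and a coboundary, and both vanish on $\ker\psi$.
\end{proof}

\section{Covers with a controlled fiber}\label{S:covers}

Fix an admissible group $T=\bG(\FF_p)$, where $\bG$ is the split group over $\ZZ$ of type $G_2$, $F_4$ or $E_8$. The group $\bG$ is both adjoint and simply connected. Let $\g$ be its Lie algebra, $h<p$ its Coxeter number and $\mathcal E$ its set of exponents. In the three cases, $\mathcal E$ is
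\[
\{1,5\},\qquad\{1,5,7,11\},\qquad\{1,7,11,13,17,19,23,29\}.
\]
Every exponent $m\neq1$ is odd and satisfies $3\leq m\leq h-1\leq p-2$.

A \emph{$T$-cover} is a Galois cover $Y\to\PP^1_\QQ$ with group $T$, where $Y$ is a smooth, projective and geometrically irreducible curve. For a field $k\supseteq\QQ$ and a point $s\in\PP^1(k)$ that is not a branch point, the fiber over $s$ gives a homomorphism $\beta_s\colon\Gal(\overline k/k)\to T$, well defined up to conjugacy. In this section we prove the following.

\begin{proposition}\label{P:cover}
There are a $T$-cover that is unramified over $0$, and a finite set of primes $S_T$, with the following properties.
\begin{enumerate}[\rm(i)]
\item\label{i} The homomorphism $\beta_0\colon\Gamma\to T$ is unramified at every prime $v\neq p$.
\item\label{ii} There are cocycles $c_m\colon\Gamma\to\FF_p(m)$ such that $\beta_0$ is a composition
\[
\Gamma\xrightarrow{((c_m),\,\omega)}\Big(\bigoplus_{m\in\mathcal E-\{1\}}\FF_p(m)\Big)\rtimes\FF_p^\times\hookrightarrow T.
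\]
\item\label{iii} If $v\notin S_T$, $k/\QQ_v$ is a finite extension and $s\in k$ is not a branch point, then the image of inertia under $\beta_s$ has order at most $2$.
\item\label{iv} If $v\notin S_T$, then $\beta_s$ is trivial for some $s\in\QQ_v$ that is not a branch point.
\end{enumerate}
\end{proposition}

Note that (\ref{i}) includes the primes that divide the order of $T$.

\subsection{Rigid triples}

We use three conjugacy classes of $\bG$ in characteristic $0$. The class $C_0$ is the regular unipotent class. The class $C_1$ consists of the involutions with centralizer of type $A_1\tilde A_1$, $A_1C_3$ or $D_8$, respectively. For $G_2$ and $E_8$, the class $C_\infty$ is the unipotent class $\tilde A_1$ or $4A_1$, respectively. For $F_4$, it consists of the products of an involution with centralizer of type $B_4$ and a long root element of that centralizer. The dimensions of the three centralizers add up to $\dim\g$:
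\begin{equation}\label{E:dims}
2+6+6=14,\qquad 4+24+24=52,\qquad 8+120+120=248.
\end{equation}

\begin{theorem}[Guralnick--Malle, Guralnick--L\"ubeck--Yu]\label{T:rigid}
The triples in $C_0\times C_1\times C_\infty$ with entries in $\bG(\QQ_p)$ and product $1$ form a single $\bG(\QQ_p)$-orbit. Each of them generates a Zariski dense subgroup. One of them, say $(g_0,g_1,g_\infty)$, generates a dense subgroup of $\bG(\ZZ_p)$.
\end{theorem}
\begin{proof}
See \cite[Theorem~1.2]{GM} for $G_2$ and $E_8$, and \cite[Theorem~1.3]{GLY} for $F_4$. The numbering is that of the arXiv versions.
\end{proof}

Let $\pi$ be the \'etale fundamental group of $\PP^1_\QQ-\{0,1,\infty\}$, with coordinate $t$, and let $\overline\pi$ be its geometric subgroup. The group $\overline\pi$ has inertia generators $\gamma_0,\gamma_1,\gamma_\infty$ with the single relation $\gamma_0\gamma_1\gamma_\infty=1$. Define a surjection $\rho\colon\overline\pi\to\bG(\ZZ_p)$ by $\rho(\gamma_i)=g_i$. The next lemma is the usual rigidity argument.

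\begin{lemma}
The map $\rho$ extends to a homomorphism $\rho\colon\pi\to\bG(\ZZ_p)$.
\end{lemma}
\begin{proof}
Take $\sigma\in\pi$. The element $\sigma\gamma_i\sigma^{-1}$ is conjugate in $\overline\pi$ to $\gamma_i^{\chi(\sigma)}$, where $\chi\colon\pi\to\widehat\ZZ^\times$ is the cyclotomic character. We have $g_i^{\chi(\sigma)}\in C_i$, since the semisimple part of $g_i$ has order at most $2$. By Theorem~\ref{T:rigid}, there is a $g_\sigma\in\bG(\QQ_p)$ with
\[
\rho(\sigma\gamma\sigma^{-1})=g_\sigma\rho(\gamma)g_\sigma^{-1}\quad\text{for all }\gamma\in\overline\pi.
\]
It is unique since $\bG$ has trivial center. It normalizes $\bG(\ZZ_p)$, which is its own normalizer in $\bG(\QQ_p)$. So $\sigma\mapsto g_\sigma$ is a group homomorphism $\pi\to\bG(\ZZ_p)$ extending $\rho$. It is continuous because its graph is closed and both groups are compact.
\end{proof}

Let $\overline\rho\colon\pi\to T$ be the reduction of $\rho$ modulo $p$, and set $z=\overline\rho(\gamma_0)$.

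\begin{lemma}\label{L:centralizer}
\begin{enumerate}[\rm(i)]
\item Every unipotent element of $T$ has order dividing $p$, and $z$ is regular unipotent.
\item There is a homomorphism $\lambda\colon\FF_p^\times\to T$ with $\lambda(\delta)z\lambda(\delta)^{-1}=z^\delta$, under which the centralizer $A$ of $z$ in $T$ is isomorphic to $\bigoplus_{m\in\mathcal E}\FF_p(m)$. The summand $\FF_p(1)$ is $\langle z\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf U$ be the unipotent radical of a Borel subgroup of $\bG_{\FF_p}$, with Lie algebra $\mathfrak u$. Since $p>h$, there is an exponential isomorphism $\exp\colon\mathfrak u\to\mathbf U$, equivariant for the Borel subgroup, where $\mathfrak u$ has the Campbell--Hausdorff group law \cite[\S5]{Seitz}. In particular, $\mathbf U(\FF_p)$ has exponent $p$.

The elements $\overline\rho(\gamma_i)$ generate $T$ and have product $1$, and $\g_{\FF_p}$ is a non-trivial irreducible $T$-module. By Scott's inequality \cite{Scott}, the dimensions of their three fixed spaces in $\g_{\FF_p}$ add up to at most $\dim\g$. The dimension of a fixed space cannot decrease under reduction modulo $p$. By (\ref{E:dims}), it therefore stays the same for each $i$. The fixed space of the unipotent element $z$ thus has dimension equal to the rank, so $z$ is regular.

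The regular unipotent elements of $T$ are all conjugate. We may thus assume that $z=\exp(X)$, where $X\in\mathfrak u$ is the sum of the simple root vectors. The centralizer of $z$ lies in $\mathbf U$ and equals $\exp(\mathfrak u^X)$, where $\mathfrak u^X$ is the centralizer of $X$ in $\mathfrak u$. Since $p$ is good, $\mathfrak u^X$ has a basis of vectors that are homogeneous for the grading by height, with one vector of height $m$ for each $m\in\mathcal E$ \cite[\S2]{Springer}. These heights are all odd, so $\mathfrak u^X$ is abelian. Now take for $\lambda$ the cocharacter that acts with weight $1$ on every simple root space.
\end{proof}

\subsection{The fiber at the unipotent point}

We use tangential base points as in \cite[\S15]{Deligne}. The absolute Galois group of $\QQ((t))$ maps to a decomposition group of $\pi$ at $t=0$, with inertia generated by $\gamma_0$. Take $a\in\QQ^\times$ and a compatible system of roots $(t/a)^{1/n}$. Letting $\Gamma$ act on the coefficients of Puiseux series in $t/a$, we obtain a section $\xi\colon\Gamma\to\pi$ that satisfies
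\begin{equation}\label{E:section}
\xi(\sigma)\gamma_0\xi(\sigma)^{-1}=\gamma_0^{\chi(\sigma)}.
\end{equation}
Set $\beta=\overline\rho\circ\xi$. By (\ref{E:section}) and Lemma~\ref{L:centralizer}, we have $\beta(\sigma)\in A\cdot\lambda(\omega(\sigma))$. Therefore
\[
\beta=\big((c_m)_{m\in\mathcal E},\,\omega\big)\colon\Gamma\to A\rtimes\FF_p^\times
\]
for cocycles $c_m\colon\Gamma\to\FF_p(m)$.

Changing $a$ and the roots multiplies $\xi$ by a Kummer cocycle with values in the inertia group $\widehat\ZZ(1)$. This adds the reduction of that cocycle to $c_1$. By Kummer theory, every cocycle $\Gamma\to\FF_p(1)$ is such a reduction. We may thus choose $a$ and the roots so that $c_1=0$, and we do so from now on.

\begin{lemma}\label{L:unramified}
The homomorphism $\beta$ is unramified at every prime $v\neq p$.
\end{lemma}
\begin{proof}
We first work in characteristic $0$. Set $r=\rho\circ\xi$ and $X=\log g_0\in\g_{\QQ_p}$. The centralizer of the regular unipotent element $g_0$ in $\bG(\QQ_p)$ is the abelian group $\exp(\mathfrak c)$, where $\mathfrak c$ is the centralizer of $X$ in $\g_{\QQ_p}$. The $p$-adic cyclotomic character is trivial on $I_v$, so (\ref{E:section}) shows that $r(I_v)$ centralizes $g_0$. We obtain a homomorphism
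\[
\log r\colon I_v\to\mathfrak c.
\]
Its image is a pro-$p$ group, so it factors through the tame quotient $\ZZ_p(1)$ of $I_v$. If $\phi\in\Gamma_v$ is an arithmetic Frobenius element, then $r(\phi)$ therefore acts on this image as multiplication by $v$.

By (\ref{E:section}), $r(\phi)$ sends $X$ to $vX$. It thus differs by an element of the centralizer of $g_0$ from the value at $v$ of a cocharacter that gives the grading by height. The centralizer acts trivially on $\mathfrak c$, so the eigenvalues of $r(\phi)$ on $\mathfrak c$ are the distinct numbers $v^m$ with $m\in\mathcal E$. The eigenspace for $v$ is the line $\QQ_pX$.

Take any $\sigma\in I_v$. We have shown that $r(\sigma)=\exp(bX)$ for some $b\in\QQ_p$. Suppose that $b\notin\ZZ_p$. Then $g_0=r(\sigma)^{1/b}$ with $1/b\in p\ZZ_p$, so $z$ is the $p$-th power of a unipotent element of $T$. This contradicts Lemma~\ref{L:centralizer}. So $b\in\ZZ_p$ and $\beta(\sigma)\in\langle z\rangle$. Since $c_1=0$, we conclude that $\beta(\sigma)=1$.
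\end{proof}

\subsection{Proof of Proposition~\ref{P:cover}}

We have $\overline\rho(\overline\pi)=T$, so $\overline\rho$ defines a $T$-cover of the $t$-line. Let $Y\to\PP^1_\QQ$ be its normalized pullback along $t=as^p$. The geometric monodromy group of the pullback is a normal subgroup of $T$ of index dividing $p$, and hence equals $T$. So $Y$ is again a $T$-cover.

The inertia groups over $s=0$ and $s=\infty$ are generated by conjugates of $z^p=1$ and $\overline\rho(\gamma_\infty)^p$. The latter element has order at most $2$, since $\overline\rho(\gamma_\infty)^2$ is unipotent. The remaining branch points satisfy $as^p=1$ and have inertia of order at most $2$. The section $\xi$ fixes $s=(t/a)^{1/p}$, so the fiber over $s=0$ is described by $\beta$. Parts (\ref{i}) and (\ref{ii}) now follow from Lemma~\ref{L:unramified} and the equality $c_1=0$.

For all but finitely many $v$, the cover extends to a tame cover of $\PP^1_{\ZZ_v}$ whose branch divisor is \'etale over $\ZZ_v$. All ramification indices divide $2$, so (\ref{iii}) follows from Abhyankar's lemma, cf.~\cite{Beckmann}. By the Weil bounds and Hensel's lemma, $Y(\QQ_v)$ is infinite for all but finitely many $v$. A fiber that contains a $\QQ_v$-point and is unramified splits completely, which gives (\ref{iv}). \qed

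\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

We keep the notation and hypotheses of Theorem~\ref{T:main}. Let $\varphi_0\colon\Gamma\to\Gal(K/\QQ)$ be the quotient map.

\subsection{A chain of subgroups}\label{SS:chain}

Choose normal subgroups
\[
N=N_0\supsetneq N_1\supsetneq\cdots\supsetneq N_n=1
\]
of $E$ such that $M_i:=N_i/N_{i+1}$ is a minimal normal subgroup of $E/N_{i+1}$. Set $E_i=E/N_i$.

If $M_i$ is abelian, then it is an $\ell$-group with $\ell\in\Pi$. Otherwise, $M_i\cong T^\Omega$ for an admissible group $T$ and a finite set $\Omega$. An admissible group has trivial center and no outer automorphisms, so $\Aut(M_i)=T^\Omega\rtimes\operatorname{Sym}(\Omega)$. The natural map from $E_{i+1}$ to the fiber product of $\Aut(M_i)$ and $E_i$ over $\operatorname{Sym}(\Omega)$ is injective, and the two groups have the same order. Therefore
\begin{equation}\label{E:wreath}
E_{i+1}=T^\Omega\rtimes E_i,
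\end{equation}
where $E_i$ acts by permuting the coordinates. It is transitive on $\Omega$ by the minimality of $M_i$. Let $\iota_i\colon E_i\to E_{i+1}$ be the section given by (\ref{E:wreath}).

Define subgroups $H_i$ of $E$ by descending induction. Set $H_n=E$. If $M_i$ is abelian, set $H_i=H_{i+1}$. If $M_i$ is non-abelian, let $H_i$ be the inverse image of $\iota_i(E_i)$ under $H_{i+1}\to E_{i+1}$.

\begin{lemma}\label{L:H}
For each $i$, the map $H_i\to E_i$ is surjective and its kernel is a solvable $\Pi$-group.
\end{lemma}
\begin{proof}
This is clear for $i=n$. Assume that it holds for $i+1$. Surjectivity for $i$ follows from the definition. If $M_i$ is abelian, then $H_i\cap N_i$ is an extension of $M_i$ by $H_{i+1}\cap N_{i+1}$. If $M_i$ is non-abelian, then $H_i\cap N_i=H_{i+1}\cap N_{i+1}$.
\end{proof}

\subsection{The local conditions}

For each non-abelian composition factor $T$ of $N$, fix a cover $Y_T\to\PP^1_\QQ$ and a set $S_T$ as in Proposition~\ref{P:cover}. Write $\beta^T_s$ for its specializations.

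\begin{lemma}\label{L:Pv}
For every prime $v$, there is a $\Pi$-projective quotient $P_v$ of $\Gamma_v$ through which $\varphi_0|_{\Gamma_v}$ and all the $\beta_0^T|_{\Gamma_v}$ factor.
\end{lemma}
\begin{proof}
First suppose that $v\notin\Sigma$. All the $\beta_0^T$ are unramified at $v$. By (\ref{c}), we can apply Lemma~\ref{L:easy} to a completion of $K$.

Next suppose that $v=p\in\Sigma-\Pi$. Let $k/\QQ_p$ be the extension cut out by $\varphi_0$ and all the $\beta_0^T$. By (\ref{d}) and Proposition~\ref{P:cover}, every prime factor of its ramification index divides $p(p-1)$. No such prime lies in $\Pi$, by (\ref{a}). So Lemma~\ref{L:easy} applies to $k$.

Finally suppose that $v=p\in\Sigma\cap\Pi$. Let $U$ be the unramified extension of $\QQ_p$ with Galois group $\prod_{\ell\neq p}\ZZ_\ell$. With $\mathcal L_p$ as in Proposition~\ref{P:free}, define
\[
P_p=\Gal(\mathcal L_pU/\QQ_p)\subseteq\Gal(\mathcal L_p/\QQ_p)\times\prod_{\ell\neq p}\ZZ_\ell.
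\]
The Sylow $p$-subgroup of the product is free. For $\ell\in\Pi-\{p\}$, its Sylow $\ell$-subgroup is $\ZZ_\ell$, since $\ell\nmid p-1$. So $P_p$ is $\Pi$-projective.

By (\ref{d}), the map $\varphi_0|_{\Gamma_p}$ factors through $\Gal(U/\QQ_p)$. If $T$ has characteristic $p'\neq p$, then $\beta_0^T$ is unramified at $p$, and every prime factor of the order of its image divides $p'(p'-1)$. We have $p\nmid p'-1$ by (\ref{a}), so $\beta_0^T|_{\Gamma_p}$ also factors through $\Gal(U/\QQ_p)$. If $T$ has characteristic $p$, then $\beta_0^T|_{\Gamma_p}$ factors through $\Gal(\mathcal L_p/\QQ_p)$. This follows from Propositions~\ref{P:cover}(\ref{ii}) and \ref{P:free}, since $\mathcal E-\{1\}\subseteq J$.
\end{proof}

Let $S_0$ be a finite set of primes that contains all the sets $S_T$ and all the primes that ramify in $K$. We will construct surjections $\varphi_i\colon\Gamma\to E_i$, each lifting the previous one, that satisfy:
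\begin{itemize}
\item[$(\mathrm A_i)$] for $v\in S_0$, the map $\varphi_i|_{\Gamma_v}$ factors through $P_v$;
\item[$(\mathrm B_i)$] for $v\notin S_0$, the map $\varphi_i|_{\Gamma_v}$ lifts to $H_i$.
\end{itemize}
Both conditions depend only on the conjugacy classes of the maps $\varphi_i|_{\Gamma_v}$. Condition $(\mathrm A_0)$ holds by Lemma~\ref{L:Pv}. Condition $(\mathrm B_0)$ holds because an unramified homomorphism always lifts.

Now suppose that $\varphi_i$ has been constructed for some $i<n$, and let $K_i$ be the fixed field of its kernel.

\subsection{Abelian case}\label{SS:abelian}

Suppose that $M_i$ is abelian. We apply Theorem~\ref{T:Neukirch} to $\varphi_i$ and $H_i\to E_i$.

Take any $\ell\in\Pi$. If $K_i$ contained $\mu_\ell$, then $\Gal(K_i/K)\cong N/N_i$ would have an abelian quotient of even order by (\ref{b}). This is impossible since $2\notin\Pi$. By Lemma~\ref{L:H}, the kernel of $H_i\to E_i$ is thus solvable of order prime to the number of roots of unity in $K_i$.

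For $v\notin S_0$, a local lift exists by $(\mathrm B_i)$. For $v\in S_0$, condition $(\mathrm A_i)$ and Lemma~\ref{L:lift} give a local lift that factors through $P_v$. So there is a surjective lift $\psi\colon\Gamma\to H_i$ of $\varphi_i$ such that $\psi|_{\Gamma_v}$ factors through $P_v$ for all $v\in S_0$.

Recall that $H_i=H_{i+1}$, and let $\varphi_{i+1}$ be the composition of $\psi$ with $H_{i+1}\to E_{i+1}$. It is a surjective lift of $\varphi_i$ that satisfies $(\mathrm A_{i+1})$. It satisfies $(\mathrm B_{i+1})$ because $\psi$ lifts it to $H_{i+1}$.

\subsection{Non-abelian case}\label{SS:nonabelian}

Suppose that $M_i=T^\Omega$ is non-abelian. We use the product of covers that underlies Matzat's theorem \cite[Ch.~IV, \S3]{MM}, and keep track of the local behavior. See \cite{BN} for related results with local conditions when the kernel is a product of symmetric groups.

Let $k\subseteq K_i$ be the fixed field of the stabilizer of a point of $\Omega$, so that $\Omega=\Hom(k,\Qbar)$ as a $\Gamma$-set. The group $E_{i+1}=T^\Omega\rtimes E_i$ acts on
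\[
Z=Y_T^\Omega\times_\QQ\operatorname{Spec}K_i,
\]
where $E_i$ permutes the factors of $Y_T^\Omega$ and acts on $K_i$ through $E_i\cong\Gal(K_i/\QQ)$. The scheme $Z$ is irreducible since $Y_T$ is geometrically irreducible. The quotient $Z/E_{i+1}$ is the Weil restriction $\Res_{k/\QQ}\PP^1$. It contains, as a dense open subset, an affine space whose set of $\QQ$-points is $k$. Each $s\in k$ outside the branch locus thus gives a lift
\[
\varphi^s\colon\Gamma\to E_{i+1}
\]
of $\varphi_i$. Similarly, each point of $k\otimes\QQ_v$ outside the branch locus gives a lift of $\varphi_i|_{\Gamma_v}$. The conjugacy class of this local lift is a locally constant function of the point, by Krasner's lemma.

The diagonal copy of $Y_T\times\operatorname{Spec}K_i$ in $Z$ is a Galois cover of the diagonal $\PP^1$ with group $T\times E_i$. So the local lift attached to a point $s_v\in\QQ_v\subseteq k\otimes\QQ_v$ is
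\begin{equation}\label{E:diagonal}
\sigma\mapsto\operatorname{diag}\big(\beta^T_{s_v}(\sigma)\big)\cdot\iota_i(\varphi_i(\sigma)).
\end{equation}

Let $S$ be the union of $S_0$ and the set of primes that ramify in $K_i$. For $v\in S_0$, set $s_v=0$. For $v\in S-S_0$, use Proposition~\ref{P:cover}(\ref{iv}) to choose $s_v\in\QQ_v$ with $\beta^T_{s_v}$ trivial. Hilbert's irreducibility theorem is compatible with weak approximation on affine space \cite{Ekedahl}. There is thus an $s\in k$ such that $\varphi^s$ is surjective and $\varphi^s|_{\Gamma_v}$ is conjugate to (\ref{E:diagonal}) for all $v\in S$. Set $\varphi_{i+1}=\varphi^s$. We check the local conditions in three cases.

\smallskip
\noindent\textbf{Case 1:} $v\in S_0$. Both $\beta_0^T|_{\Gamma_v}$ and $\varphi_i|_{\Gamma_v}$ factor through $P_v$, and hence so does (\ref{E:diagonal}). This proves $(\mathrm A_{i+1})$.

\smallskip
\noindent\textbf{Case 2:} $v\in S-S_0$. The map $\varphi_{i+1}|_{\Gamma_v}$ is conjugate to $\iota_i\circ\varphi_i|_{\Gamma_v}$. By $(\mathrm B_i)$, there is a lift $\psi_v\colon\Gamma_v\to H_i$ of $\varphi_i|_{\Gamma_v}$. The image of $H_i$ in $E_{i+1}$ is $\iota_i(E_i)$, so $\psi_v$ is also a lift of $\iota_i\circ\varphi_i|_{\Gamma_v}$ to $H_{i+1}$.

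\smallskip
\noindent\textbf{Case 3:} $v\notin S$. The map $\varphi_i$ is unramified at $v$, so $\varphi_{i+1}(I_v)\subseteq T^\Omega$. The projection of this group to the factor indexed by $\tau\colon k\to\Qbar\subseteq\Qbar_v$ is the image of inertia under $\beta^T_{\tau(s)}$. It has order at most $2$ by Proposition~\ref{P:cover}(\ref{iii}). So $\varphi_{i+1}(I_v)$ is a $2$-group. By Lemma~\ref{L:easy}, the map $\varphi_{i+1}|_{\Gamma_v}$ factors through a $\Pi$-projective group. It therefore lifts to $H_{i+1}$ by Lemmas~\ref{L:lift} and \ref{L:H}.

\smallskip
Cases 2 and 3 prove $(\mathrm B_{i+1})$.

\subsection{End of proof}

By \S\ref{SS:abelian} and \S\ref{SS:nonabelian}, the construction continues up to $i=n$. Since $E_n=E$, the map $\varphi_n\colon\Gamma\to E$ is a surjective lift of $\varphi_0$. \qed

\section{Applications}

\subsection{The groups from \S\ref{SS:exceptional}}\label{SS:ex1}

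Let $E$ be as in Theorem~\ref{T:exceptional}. Take $K=\QQ$ and $N=E$. Condition (\ref{a}) of Theorem~\ref{T:main} holds by assumption. Condition (\ref{b}) holds since every $\ell\in\Pi$ is odd, and conditions (\ref{c}) and (\ref{d}) are trivial. So $E$ is a Galois group over $\QQ$.

The same argument applies to $E^d$ for every $d\geq1$. This gives Galois extensions $L_1,\ldots,L_d$ of $\QQ$ with group $E$ such that $L_i\cap L_j=\QQ$ for $i\neq j$. Let $k$ be a number field, and take $d$ larger than the number of subfields of $k$. Two of the fields $L_i\cap k$ then coincide, and so are equal to $\QQ$. For such an $i$, we have $\Gal(L_ik/k)\cong E$. This proves Theorem~\ref{T:exceptional}.

\subsection{The groups from \S\ref{SS:PSL2}}\label{SS:ex2}

Let $p$ and $q$ be as in Theorem~\ref{T:PSL2}.

\begin{lemma}\label{L:PSL2}
There is a Galois extension $K/\QQ$ with group $\PSL_2(\FF_q)$ such that:
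\begin{enumerate}[\rm(i)]
\item for $v\neq p$, the integer $e_v$ has no prime factor larger than $3$;
\item the prime-to-$p$ part of $e_p$ divides $(p-1)/2$ or $(p+1)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
First suppose that $p=5$, so $q=5$. Let $K$ be the splitting field of $x^5+20x+16$. This polynomial has discriminant $2^{16}5^6$, is irreducible modulo $3$, and has factors of degrees $1,1,3$ modulo $7$. Its Galois group is thus $A_5\cong\PSL_2(\FF_5)$. Its Newton polygon shows that it has a root in $\QQ_2$, so $5\nmid e_2$. The prime-to-$5$ part of $e_5$ is the order of an element of $A_5$, and hence is at most $3$.

Now suppose that $p\geq7$. We use two newforms of weight $3$ from \cite[\S1.2 and \S1.3]{Zyw2}. If $q=p$, let $f$ be the one of level $27$, nebentypus of conductor $3$ and coefficient field $\QQ(i)$. If $q=p^3$, let $f$ be the one of level $160$ and nebentypus of conductor $20$; its coefficient field is generated by $i$ and the cubic subfield of $\QQ(\mu_{13})$. Let $\rho_f$ be the representation attached to $f$ and a prime above $p$. Zywina proves that the projective image of the reduction of $\rho_f$ is isomorphic to $\PSL_2(\FF_q)$. Let $K$ be the corresponding field. It is unramified away from $p$ and the level.

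By the theorems of Deligne and Fontaine \cite[Theorems~2.5 and 2.6]{Edixhoven}, the reduction of $\rho_f|_{I_p}$ has characters $\omega^2$ and $1$, or $\theta^2$ and $\theta^{2p}$, where $\theta$ is a fundamental character of level $2$. Their ratio has order $(p-1)/2$ or $(p+1)/2$. This proves (ii).

Let $v$ be a prime dividing the level. A twist of the Steinberg representation either has even conductor exponent, or has conductor exponent $1$ and unramified central character. So the local component of $f$ at $v$ is not such a twist. By local-global compatibility \cite{Carayol}, the group $\rho_f(I_v)$ is finite and its characteristic polynomials are defined over the coefficient field. For a prime $\ell\geq5$, a primitive $\ell$-th root of unity has degree at least $4$ over either coefficient field. So $\rho_f(I_v)$ has no element of order $\ell$, which proves (i).
\end{proof}

Let $E$ be an extension of $\PSL_2(\FF_q)$ by a group $N$ of order prime to $p^2-1$, and take $K$ as in Lemma~\ref{L:PSL2}. The group $N$ has odd order and hence is solvable by the Feit--Thompson theorem. So $\Sigma$ is empty, and conditions (\ref{a}) and (\ref{d}) of Theorem~\ref{T:main} hold.

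Take any $\ell\in\Pi$. We have $\ell\geq5$ since $6$ divides $p^2-1$. The group $\Gal(K/\QQ)$ is perfect, so $[K(\mu_\ell):K]=\ell-1$ and condition (\ref{b}) holds. Suppose that $\ell$ divides $e_v$. Since $\ell\nmid p^2-1$, Lemma~\ref{L:PSL2} forces $v=p=\ell$. It also shows that $p-1\nmid e_p$, because $(p+1)/2<p-1$. So condition (\ref{c}) holds. Theorem~\ref{T:main} now realizes $E$ over $\QQ$, which proves Theorem~\ref{T:PSL2}.

\end{document}
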